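\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{aremark}[subsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\K}{\mathbb K}\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\m}{\mathfrak m}\newcommand{\p}{\mathfrak p}
\newcommand{\fb}{\mathfrak b}\newcommand{\fn}{\mathfrak n}\newcommand{\fz}{\mathfrak z}
\newcommand{\br}{\mathbf r}\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Sel}{Sel}
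\DeclareMathOperator{\low}{low}\DeclareMathOperator{\Nm}{Nm}
\newcommand{\As}{\mathrm{As}}\newcommand{\Frob}{\mathrm{Frob}}

\begin{document}
\title[Non-Eisenstein cohomology of $\GL_n$]{On the non-Eisenstein part of the cohomology of $\GL_n$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the vanishing conjecture of Calegari and Geraghty for $\GL_n$ over every CM field that contains an imaginary quadratic field: after localization at a non-Eisenstein maximal ideal, the mod $\ell$ cohomology lies in degrees $[q_0,q_0+l_0]$. The prime $\ell$ and the level are arbitrary, and the residual representation is only assumed to be absolutely irreducible.

The proof places a class of too small degree in a corner of the Borel--Serre boundary of a large unitary Shimura variety. There it forces Eisenstein congruences that Galois cohomology forbids.
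\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to bound the degrees in which non-Eisenstein torsion occurs in the cohomology of $\GL_n$ over a CM field. We begin with the origin of the question.

The extension of the Taylor--Wiles method by Calegari--Geraghty \cite{CG} rests on three conjectures about this cohomology: that it carries Galois representations, that these satisfy local-global compatibility, and that its non-Eisenstein part vanishes outside the range of degrees in which cusp forms contribute. The first was proved by Scholze \cite{Sch}. Caraiani and Scholze \cite{CS} proved a vanishing theorem for the Shimura varieties of $\mathrm U(n,n)$, whose boundary contains the locally symmetric spaces of $\GL_n$, in the hope of learning something about the third. Their theorem led instead to progress on the second \cite{ACC,CN,AHTW}.

Vanishing theorems for Shimura varieties are by now known in great generality \cite{CS17,CS,Kos,HL,YZ}. For $\GL_n$ itself, the results that we know of in the literature concern rational coefficients \cite{Fra}, \cite[\S2.4]{ACC}, and a few low-dimensional cases such as Bianchi manifolds. Here we prove the third conjecture.

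\subsubsection{Locally symmetric spaces}
Let $F$ be a CM field containing an imaginary quadratic field $F_0$, let $F^+$ be its maximal totally real subfield, and put $r=[F^+:\Q]$. For a neat compact open subgroup $K=\prod K_v\subset\GL_n(\A_{F,f})$, let
\[
X_K=\GL_n(F)\backslash\GL_n(\A_F)/\R_{>0}\mathrm U(n)^rK .
\]
This is an orientable manifold of dimension $2q_0+l_0$, where
\[
q_0=rn(n-1)/2,\qquad l_0=rn-1 .
\]
Fix a prime $\ell$ and a finite set of primes $S\ni\ell$ outside which $F$ and $K$ are unramified. A finite $\Z_\ell$-module $\mathcal V$ with a continuous action of $K_S$ defines a local system on $X_K$. Every maximal ideal $\m$ of the spherical Hecke algebra $\mathbb T^S$ in the support of $H^*(X_K,\mathcal V)$ has a semisimple Galois representation $\bar\rho_\m:G_F\to\GL_n(\overline{\mathbb F}_\ell)$. One calls $\m$ \emph{non-Eisenstein} if $\bar\rho_\m$ is irreducible.

\begin{theorem}\label{main}
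If $\m$ is non-Eisenstein, then $H^i(X_K,\mathcal V)_\m=0$ for $i\notin[q_0,q_0+l_0]$.
\end{theorem}

\begin{aremark}
The prime $\ell$ may be $2$, it may ramify in $F$, and the level at $\ell$ is arbitrary. We do not assume that $\bar\rho_\m$ is generic at an auxiliary prime, as in \cite{CS}, or that it has large image. The subfield $F_0$ is needed for the results that we quote. We do not treat totally real fields.
\end{aremark}

\begin{aremark}
The theorem passes to $\Z_\ell$-lattices $\mathcal V$, and shows that $H^{q_0}(X_K,\mathcal V)_\m$ is then torsion-free. It also shows that non-Eisenstein completed cohomology vanishes below degree $q_0$, and that the complexes patched in \cite{CG} have length $l_0$.
\end{aremark}

\begin{aremark}
We use Mok's classification \cite{Mok} for quasi-split unitary groups. The statements on which it was conditional are proved in \cite{AGIKMS,HD}. We also use the recent results \cite{AHTW,Hev}; see \S\ref{inputs}.
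\end{aremark}

\subsubsection{Shimura varieties}
Let $X$ be a Shimura variety for $\mathrm U(N,N)$, of dimension $d=rN^2$. By \cite{CS}, a generic class in $H^d(\partial X,\Z_\ell)$ is congruent to cusp forms. By Ribet's method \cite{Rib,BC09}, such a congruence produces non-split extensions of Galois representations. If there are no such extensions, then $H^d(\partial X,\Z_\ell)$ vanishes.

For $N=n$ the extensions lie in a Selmer group of the Asai representation of $\bar\rho_\m$. Heuristically, shifting a class from degree $i$ to degree $d$, as in \cite{ACC}, costs a local condition at $\ell$ of dimension $i$. The real places contribute $-q_0$ to the Euler characteristic. So for $i\le q_0$ one expects the Selmer group to vanish after a general twist. The difficulty is that we have no local conditions of these intermediate dimensions when $\bar\rho_\m$ and the level are arbitrary at $\ell$.

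We therefore take $N=n+m$ with $m$ large, and combine the given class $\rho$ with an ordinary class $\theta$ for $\GL_m$. Their product lives on a corner of codimension two. Write $\rho',\theta'$ for the conjugate duals. Shuffling the local characters of $\theta$ and $\theta'$ gives as many local conditions as we need, while $\rho$ stays in one block. A congruence now produces a uniserial representation with constituents $\rho,\theta,\theta',\rho'$. The expected dimension of the space of these is negative exactly when the degree of $\rho$ is less than $q_0$, and we make the space empty by twisting.

The twists are characters with values in $k[[u]]^\times$, ramified at auxiliary primes. They come from patching by ultraproducts, as in \cite{Sch18,Swe}. Lowering Selmer ranks by twisting goes back to Mazur--Rubin \cite{MR}, and the use of points over $k[[u]]$ to Skinner--Wiles \cite{SW}. Patching also removes genericity: the locus where a class persists in a given degree has bounded codimension, so it contains points with large monodromy. The ordinary parts that we use are those of Caraiani--Newton \cite{CN}.

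\subsubsection{Organization}
Section~\ref{prep} sets up the cohomology groups and ends with the main argument, which refers to the later sections. Section~\ref{galois} constructs the deformations and twists. Section~\ref{cusp} shows that they are not congruent to cusp forms. Section~\ref{boundary} analyzes the boundary.

\section{Quasi-split unitary groups}\label{prep}

Let $\cO$ be the ring of integers of a finite extension of $\Q_\ell$, enlarged when necessary, with uniformizer $\varpi$ and residue field $k$. Let $\epsilon$ be the cyclotomic character and $c$ a complex conjugation. Put $q(a)=ra(a-1)/2$. We write $\GL_a$ for $\mathrm{Res}_{F/\Q}\GL_a$ and $G_a$ for the quasi-split group $\mathrm U(a,a)$, with its standard integral model. Our normalizations are those of \cite{ACC}.

\subsection{Galois representations}\label{inputs}
We use the following results.

(G1) The Hecke algebra of $H^*(X^{\GL_a}_K,\Z/\ell^e)$ carries an $a$-dimensional determinant of $G_F$, modulo an ideal whose nilpotence degree is bounded in terms of $a$ and $F$. At a place $v\nmid\ell$ whose residue characteristic splits in $F_0$, it is compatible with the action of the Bernstein centre, and it is unramified if $K_v=\GL_a(\cO_{F_v})$ \cite{Sch}, \cite[Theorem 1.6]{Hev}. Mod $\ell$ eigensystems for $G_a$ have $2a$-dimensional Galois representations \cite{Sch}.

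(G2) The Galois representation of a regular algebraic cuspidal representation of $\GL_a$ is de Rham with the expected Hodge--Tate weights, and satisfies local-global compatibility at $\ell$ up to semisimplification \cite[\S1.2]{AHTW}. The Hodge--Tate weights of its conjugate dual are a translate of its own \cite[Lemme 4.9]{Clo}.

(G3) A discrete automorphic representation of $G_a$ with regular algebraic infinitesimal character has a parameter $\boxplus_j\Pi_j\boxtimes\mathrm{Sym}^{b_j-1}$ \cite{Mok}, hence a Galois representation $\br$. Suppose that all $b_j=1$. Then $\br$ is pure of weight $2a-1$, is de Rham with the expected weights, and satisfies local-global compatibility \cite{Car}. By \cite{BC11} it has a perfect \emph{symmetric} pairing with
\begin{equation}\label{pairing}
\langle\br(g)x,\br(cgc)y\rangle=\epsilon(g)^{1-2a}\langle x,y\rangle .
\end{equation}

\subsection{A uniform vanishing theorem}
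Let $p\ne\ell$ split completely in $F$, so that $G_a(\Q_p)=\GL_{2a}(\Q_p)^r$. Let $\Delta_p$ be the spherical Hecke operator whose Satake transform is the product, over the $r$ factors, of
\[
\prod_{i\neq j}\Big((x_i/x_j-p)\prod_{\eta}(x_i/x_j-\eta)\Big).
\]
Here $\eta$ runs over the roots of unity $\ne1$ of order at most $2a$. The following is a variant of \cite{CS}. We follow Koshikawa \cite{Kos} and the quantitative version in \cite[\S2]{AHTW}, but we need a bound independent of $p$.

\begin{thm}\label{uniform}
Let $a\ge2$. There is an integer $c_0=c_0(a,F)$ with the following property. For every neat level $K$ that is hyperspecial at $p$ and every finite $\cO[K^p]$-module $\mathcal V$, the operator $\Delta_p^{c_0}$ kills $H^j(X^{G_a}_K,\mathcal V)$ for $j<ra^2$ and $H^j_c(X^{G_a}_K,\mathcal V)$ for $j>ra^2$.
\end{thm}

\begin{proof}
By duality and \cite[Lemma 2.1.1]{CS}, it suffices to treat $H_c^j$ for the similitude group. Consider $R\Gamma_c$ with coefficients in $\cO/\varpi^e$ at infinite level at $p$. Mantovan's formula (\cite{HL}, see also \cite[\S2]{AHTW}) filters it by terms indexed by the Newton strata $b$. Up to shift and twist these are
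\[
R\Gamma_c(\mathcal M_{b,\infty})\otimes^L_{J_b(\Q_p)}R\Gamma_{c-\partial}(\mathrm{Ig}^b),
\]
where $\mathcal M_{b,\infty}$ is the local Shimura variety. The ordinary term is parabolically induced from $R\Gamma_{c-\partial}(\mathrm{Ig}^b)$. It lies in degrees $\le ra^2$ by \cite[Proposition 2.8.2]{CS}.

Define an element $z$ of the spectral Bernstein centre as follows. On tame parameters, apply the formula for $\Delta_p$ to the eigenvalues of a fixed Frobenius lift. On the other components let $z=0$. By \cite[IX.3, IX.5, IX.7]{FS}, the action of $z$ on $R\Gamma_c(\mathcal M_{b,\infty})$ agrees with its action through the integral Bernstein centre of $J_b(\Q_p)$.

If $b$ is not ordinary, then $J_b$ has a factor that is a general linear group over a non-commutative division algebra. By \cite[Theorem 1.0.3]{HKW}, the parameter of any irreducible $\Qlb$-representation of $J_b(\Q_p)$ then contains two characters with ratio $|\cdot|$, or an irreducible constituent of dimension $f\geq2$. If the latter is tame, it is induced from the unramified extension of degree $f$, and its Frobenius eigenvalues form a coset of $\mu_f$. So $z$ vanishes on all these parameters, and is zero in the Bernstein centre of $J_b(\Q_p)$. Thus $z$ kills the cohomology of $\mathcal M_{b,\infty}$, which lies in at most $2ra^2+1$ degrees.

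A bounded power of $z$ therefore kills $H^j_c$ at infinite level for $j>ra^2$. Choose the tame level so that it acts trivially on $\mathcal V$, tensor with $\mathcal V$, and take derived coinvariants under $K$. These operations are right exact, so the claim follows.
\end{proof}

\subsection{Ordinary parts}
Let $H$ be a product of groups $\GL_a$ and $G_a$. With finite coefficients, the cohomology of its locally symmetric spaces at infinite level is a complex $\pi_H$ of smooth $H(\A_f)$-representations. The Borel--Serre stratum of a parabolic $P$ with Levi $M$ has cohomology $\Ind_P^H\pi_M$; see \cite[\S3]{NT} and \cite{CN}. Induction is unnormalized.

Let $Q=LN_Q$ be a standard parabolic of $H(\Q_\ell)$, let $Z_L$ be the centre of $L$, and let $N_0$ be the group of integral points of $N_Q$. Let $J_Q\pi$ be obtained from $R\Gamma(N_0,\pi)$ by inverting the Hecke operators of the elements of $Z_L$ that contract $N_0$.

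Let $K_L\subset L$ be compact open. Let $V_L$ be the standard lattice in the $N_Q$-coinvariants of an algebraic representation $V_\lambda$ of $H$, twisted by a smooth character of $K_L$. By Hida theory, $R\Gamma(K_L,J_Q\pi_H\otimes V_L)$ is the ordinary direct summand of the cohomology in weight $\lambda$ at a finite level at $\ell$. See \cite[\S2.2]{CN}. The proof uses only the Iwahori decomposition and the weight decomposition of the lattice, so it applies also when $\ell$ is not split.

\begin{lem}\label{geom}
Let $P=MU$ be a standard parabolic.
\begin{enumerate}
\item $J_Q\Ind_P^H\pi$ has a functorial filtration indexed by the cells $w\in P\backslash H/Q$, with graded pieces
\[
\Ind_{L\cap w^{-1}Pw}^L\big((J_{M\cap wQw^{-1}}\pi)^w\otimes\delta_w\big)[-l_w].
\]
Here $l_w=\dim_{\Q_\ell}(N_Q\cap w^{-1}Uw)$, and $\delta_w^{-1}$ is the unit part of the determinant of the adjoint action on this group.
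\item Let $\pi\to\pi_1$ be a map. The kernel and the cokernel of the induced map on $H^j(K_L,J_Q\Ind_P^H(-)\otimes V_L)$ are filtered by the corresponding kernels and cokernels for the cells.
\end{enumerate}
\end{lem}

\begin{proof}
This is the geometric lemma, cf.\ \cite[\S5.3]{ACC} and \cite{Hey}; we recall the argument. Filter $P\backslash H$ by closed unions of $Q$-orbits. On the orbit of $w$, the contracting elements move any compact set into $PwLN_0$. By Shapiro's lemma, this subset contributes the induction to $L$ of $R\Gamma(N_0\cap w^{-1}Pw,\pi)$. The group $N_0\cap w^{-1}Uw$ acts trivially on $\pi$. A strictly contracting element acts on its cohomology by the transfer, which is nilpotent below the top degree and invertible in the top degree. This gives (1).

Restriction of sections to a closed $K_LN_0$-stable subset is the filtered colimit of the restrictions to its stable open and closed neighbourhoods. These split, functorially in $\pi$. So the functors in (2) give short exact sequences before the Hecke operators are inverted, and hence also afterwards.
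\end{proof}

\subsection{Two eigenclasses}\label{classes}
From now on, suppose that a non-Eisenstein eigensystem $\bar\rho_0$ for $\GL_n$ occurs in a degree less than $q(n)$. In particular $n\ge2$. By Hochschild--Serre, the same holds with coefficients $k$ at every sufficiently deep principal level.

Put $g=8r+4n$. Let $m=2m_1$, where $m_1$ is a prime that is sufficiently large in terms of $n,r,\ell$. Put $N=n+m$, $G=G_N$ and $d=rN^2$. For a Galois representation $Y$, write $Y'=Y^{c,\vee}\otimes\epsilon^{1-2N}$.

Fix a place $v_0\mid\ell$ of $F$ and an embedding $\tau_0:k(v_0)\to k$. Define $k$-valued characters of $(\cO_F\otimes\Z_\ell)^\times$ by
\[
\kappa_a=\Nm^{a-1}\tau_0^2\quad(a\text{ odd}),\qquad\kappa_a=\Nm^{a-1}\quad(a\text{ even}).
\]

\begin{lem}\label{theta}
There is a Borel-ordinary cuspidal eigenclass for $\GL_m$ in degree $q(m)$, on which the diagonal units act by the Teichm\"uller lift of $(\kappa_1,\dots,\kappa_m)$, and whose residual representation $\bar\theta_0$ has the following properties.
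\begin{enumerate}
\item For $v\mid\ell$, its restriction to $G_{F_v}$ is a sum of distinct characters.
\item The semisimple elements of $\bar\theta_0(G_{F(\mu_\ell)})$ generate an absolutely irreducible group.
\end{enumerate}
\end{lem}

\begin{proof}
Write $F=F^+(\sqrt\alpha)$. Let $E_1/F^+$ be cyclic of degree $m_1$ and split at $\ell$. Choose a totally positive $\beta\in E_1$ that is $\ell$-adically close to $\alpha$, and has odd valuation at exactly one place above some prime split completely in $E_1F(\mu_\ell)$. Then $E=E_1F(\sqrt\beta)$ is CM, and its Galois closure over $F(\mu_\ell)$ has group $\Z/2\wr\Z/m_1$. Each $v\mid\ell$ of $F$ splits completely in $E$, and $c$ fixes no $\ell$-adic place of $E$. So we can number the places $v_1,\dots,v_m$ above each $v$ in such a way that $(v_a)^c=(v^c)_{m+1-a}$.

Take an algebraic Hecke character of $E$ with Hodge--Tate weight $a-1$ at every $v_a$. Its automorphic induction \cite{AC}, suitably normalized, has weight zero and is ordinary. We may twist the Hecke character by a finite order character with prescribed components at finitely many places \cite[Lemma 4.1.1]{CHT}. In this way we arrange the action of the units and (1). We also arrange that its reduction is tamely ramified at exactly one place above some totally split prime.

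Inertia at that place gives a semisimple pseudo-reflection supported on one coordinate. The elements of order $m_1$ in the wreath product generate a transitive group. This gives (2), and hence cuspidality.
\end{proof}

Enlarge $S$ so that both classes are unramified outside $S$ and $\cO_F[1/S]$ is principal. Choose a prime $\ell'\equiv-1\pmod{24\ell}$ with $\ell'>6N$. We take it prime to the orders of the mod $\ell$ eigencharacters at $\ell$ of the two classes, and to the degree of a Galois number field $F_1^\circ\supset F(\mu_\ell)$, unramified outside $S$, that splits $\bar\rho_0$ and $\bar\theta_0$. Note that $2,3,\ell$ are squares modulo $\ell'$, and $-1$ is not.

By Chebotarev, there is a Dirichlet character $\omega$ of order $\ell'$ and prime conductor with $\omega(p)\neq1$ for all $p\in S$. Add its conductor to $S$, and let $F_1$ be the compositum of $F_1^\circ$ and the field of $\omega$.

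Twist the two classes by $\omega^3$ and $\omega$ respectively, and regard their product as a class on the Levi subgroup $\GL_n\times\GL_m$ of $G$. The resulting eigensystem for $G$ has Galois representation
\[
\bar\br=\bar\rho\oplus\bar\theta\oplus\bar\theta'\oplus\bar\rho',
\]
where $\bar\rho=\bar\rho_0\omega^3$ and $\bar\theta=\bar\theta_0\omega$ up to powers of $\bar\epsilon$. We always name an eigensystem on a Levi factor by its contribution to $\bar\br$. A representation has \emph{exponent} $e$ if its twist by $\omega^{-e}$ has image of order prime to $\ell'$. The four summands have exponents $3,1,-1,-3$, and these can be read off on any decomposition group above $S$.

Fix a deep principal level at all primes of $S$; at $\ell$ it is used only for $\GL_n$. Let $i$ be the least degree in which $\bar\rho$ occurs at this level with coefficients $k$. Let $i_\theta$ be the least degree in which $\bar\theta$, with its ordinary eigencharacter, occurs. The compactly supported cohomology of $\GL_a$ vanishes below degree $a-1$ \cite{BS}, and non-Eisenstein cohomology is compactly supported. Hence
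\begin{equation}\label{degrees}
i\le q(n)-1,\qquad m-1\le i_\theta\le q(m).
\end{equation}
Put
\[
D=\big\lfloor\tfrac23\sqrt{i_\theta/r}\big\rfloor,\qquad j_0=i+i_\theta+2rnD,\qquad t_{\max}=q(n)+q(m)+2rnD+1 .
\]
Then $D<m/2$, and \eqref{degrees} gives $j_0+2\le t_{\max}$. This is where we use that $i$ is too small.

\subsection{Words}\label{words}
A \emph{word} $w$ is a sequence consisting of $m$ letters $\theta$, $m$ letters $\theta'$, a run of $n$ consecutive letters $\rho$, and a run of $n$ consecutive letters $\rho'$. We require that reversing it exchanges primed and unprimed letters, and that its unprimed letters read
\begin{equation}\label{unprimed}
\theta^{m-D}\rho^n\theta^D .
\end{equation}
Let $\sigma\in\{\rho,\rho'\}$ be the run in the first half. The word has \emph{type I} if $\sigma=\rho$ and \emph{type II} otherwise. In both cases at most $D$ letters $\theta'$ precede $\sigma$.

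A word also carries at most $g$ \emph{marks}. A mark is an adjacent pair $\theta'\theta$ in the first half, made of the $b$-th letter $\theta'$ and the $a$-th letter $\theta$ with $a,b$ odd. The \emph{count} of $w$ is
\[
t(w)=r\cdot\#\{\text{pairs of letters, a primed one before an unprimed one}\}-\#\{\text{marks}\}.
\]
The marks serve to reach counts that are not divisible by $r$.

\begin{lem}\label{counts}
Every integer in $[m,j_0+2]$ is the count of a word of type I. The integer $j_0+1$ is the count of a word of type II.
\end{lem}

\begin{proof}
The count of an unmarked word is $r\sum(2x-1)$, where $x$ runs over the positions of the primed letters in the first half, numbered from the centre. Let the first half end with $(\theta\theta')^{g/2}$. Of these pairs, $2r+n$ can be marked once their letters are interchanged. Interchanging $e$ of them and marking $e'\le e$ raises the count by $2re-e'$. This takes every value in $[4r^2,4r^2+2rn]$. So it suffices to vary the rest of the first half in steps of at most $2rn$.

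Put $s=\sqrt{i_\theta/r}$. Then $s\le m/\sqrt2$, $s\to\infty$ with $m$, and $j_0=rs^2+O(s)$.

For type I, use $e$ further letters $\theta'$, where $1\le e\le D-g$. Start with them next to the last $g$ positions and move them one step at a time to the beginning, jumping over the run of $\rho$. Each step adds $2r$ or $2rn$. The count goes from at most $r(e+g)^2$ to at least $r(2me-e^2)$. The ranges for consecutive $e$ overlap. The last one ends above $rms-O(m)$, which exceeds $j_0+2$.

For type II, move $\theta'^D\rho'^n$ in the same way. The count goes from at most $\frac49rs^2+O(s)$ to at least $rms-O(m)$.
\end{proof}

For each place $v\mid\ell$ of $F$, cut $w$ into \emph{blocks}: the two runs and the single letters. The marks modify this. If $F_{v_0}\neq\Q_\ell$, each marked pair forms one block at $v_0$, and its mirror image forms one block at $v_0^c$; we call these \emph{$2$-blocks}. If $F_{v_0}=\Q_\ell$, we instead interchange the two letters at these places.

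The blocks define a standard parabolic $Q=LN_Q$ of $G(\Q_\ell)$. The letters define a cell, again denoted $w$, for the standard parabolic with Levi $\GL_n\times\GL_m$ and for the two maximal parabolics containing it. Let $K_L$ be the fixed principal congruence subgroup on the blocks of $\sigma$, and the standard maximal compact subgroup on the other blocks.

Through Lemma~\ref{geom}, the class $\bar\rho\otimes\bar\theta$ and the cell $w$ give a character of the units in the slots $\theta,\theta'$. Consider a $2$-block, and the element with entry $x$ in the slot $\theta$ and $x^{-1}$ in the slot $\theta'$. There are $a-1$ letters $\theta$ before the block and $m-b$ letters $\theta'$ after it, and the roots involving $\rho,\rho'$ cancel in pairs. So this element acts by
\[
\kappa_a(x)\,\kappa_{m+1-b}(x^c)\,\Nm(x)^{-(a-1)-(m-b)}=\tau_0(x)^2 .
\]
Multiply the character on each $2$-block by $(x,y)\mapsto\tau_0(y/x)$. It then factors through the determinant, and we obtain a character $\kappa_w$ of $K_L$.

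For each word, fix a dominant weight $\lambda$ that is a character on every $2$-block. We call a Hodge--Tate weight \emph{unmarked} if it does not belong to a $2$-block. By letting the weights grow rapidly, we arrange that for some embedding of $F$:
\begin{equation}\label{generic}
\text{sets of Hodge--Tate weights with equal sums have the same unmarked elements.}
\end{equation}
Choose the twist in $V_L$ to be tame and such that $V_L/\varpi$ is a sum of copies of $\kappa_w^{-1}$.

\subsection{Patched cohomology}\label{patch}
Fix a non-principal ultrafilter on the indices $\nu\in\mathbb N$, and write $\prod^*$ for ultraproducts. An \emph{auxiliary place} is a sequence $v=(v_\nu)$ of degree one places of $F$, with constant Frobenius class in $F_1$, over primes $p_\nu\notin S$ with $p_\nu\to1$ in $\Z_\ell$ and $\omega(p_\nu)\ne1$. Given finitely many auxiliary places, let $\Sigma_\nu$ consist of $S$ and their residue characteristics.

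Consider the Galois group over $\Q$ of the maximal pro-$\ell$ extension of $F_1$ unramified outside $\Sigma_\nu$. Its pro-$\ell$ subgroup fixing $F_1$ has boundedly many generators, so its quotient by the $j$-th Frattini subgroup of the latter has bounded order. Taking $\prod^*$ and then the limit over $j$ gives a topologically finitely generated profinite group $\Gamma_\Q$. Let $\Gamma\supset\Gamma_F\supset\Gamma_{F_1}$ be the subgroups corresponding to $F^+,F,F_1$.

By Chebotarev, every $\gamma\in\Gamma_F$ with $\epsilon(\gamma)=1$ and $\omega(\gamma)\ne1$ is the Frobenius element of a new auxiliary place. Adding it replaces $\Gamma$ by a group surjecting onto it. Let $\gamma_0\in\Gamma_F$ have order $\ell'$, and put $\zeta=\omega(\gamma_0)$.

At an auxiliary place we use the level structure of \cite{Tho,MT}. Let $L_v\subset\GL_{2N}(F_{v_\nu})$ be the Levi subgroup with one block for each eigenvalue $\alpha$ of $\bar\br(\Frob_v)$. Let $\Lambda_\nu$ be the group ring over $\cO$ of the product, over all $v$ and $\alpha$, of the $\ell$-parts of $k(v_\nu)^\times$. The determinants of the blocks make $L_v(\cO_{F_{v_\nu}})$ act on any $\Lambda_\nu$-module $V$. We take the Jacquet module, localize it where each block has the unramified scalar parameter $\alpha$, tensor with $V$, and take derived $L_v(\cO_{F_{v_\nu}})$-invariants. This is a direct summand of the cohomology at parahoric level. The same definition applies to Levi subgroups of $G$. It has two properties.

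First, for $V=\cO$ it gives the localized cohomology at hyperspecial level. Indeed, as $p_\nu\equiv1\pmod\ell$, the Hecke operators between the two levels are, modulo $\varpi$, those of the Weyl groups $W_{L_v}\subset W$ inside $\Z^{2N}\rtimes W$. The group $W_{L_v}$ is the stabilizer of the Satake parameter. So restriction followed by projection is inverse to corestriction modulo $\varpi$.

Second, on a boundary stratum it agrees with the corresponding functor for the Levi subgroup. Indeed, the four summands of $\bar\br$ share no Frobenius eigenvalue, so by (G1) only one term of the usual geometric lemma survives. At the primes of $S\setminus\{\ell\}$, the Iwasawa decomposition shows that parabolic induction only introduces a multiplicity. We suppress this multiplicity.

Now fix a word. Let $X_\nu$ be the locally symmetric space for $G$ with these level structures and with $R\Gamma(K_L,J_Q(-)\otimes V_L)$ at $\ell$. Let $\mathbb T_\nu$ be generated over $\Lambda_\nu$ by the spherical operators at split places outside $\Sigma_\nu$, by $Z_L$, and by the usual operator $T_{v_0}$ of each factor $\GL_2(F_{v_0})$ coming from a mark. Let $\tilde\m$ be the maximal ideal that contains these $T_{v_0}$ and is otherwise given by $\bar\rho\otimes\bar\theta$ in the cell $w$. All cohomology is localized at $\tilde\m$.

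By the first property, the complexes for $X_\nu$ and for its boundary strata have minimal free models over $\Lambda_\nu$ of constant ranks. They patch to perfect complexes over $\Lambda_\infty=\cO[[x_{v,\alpha}]]$. Explicitly, for any of these spaces $Y$ and a finite $\Lambda_\infty$-module $V$, put $H^j(Y,V)=\prod^*H^j(Y_\nu,V)$. For finitely generated $V$, take inverse limits. These operations are exact, and $\mathbb T=\prod^*\mathbb T_\nu$ acts.

The same applies to $\GL_n$ and $\GL_m$. A \emph{deformation} $\rho$ of $\bar\rho$ over a power series ring $R$ over $k$ is a local map $\Lambda_\infty\to R$ together with an $R$-valued eigensystem lifting $\bar\rho$ that occurs in $H^i(-,R)\otimes\mathrm{Frac}\,R$. For $\bar\theta$ we use ordinary cohomology in degree $i_\theta$. By (G1), a deformation has a representation of $\Gamma_F$ over $R$, which we denote by the same letter.

We will use deformations over $\Lambda/\varpi$, where $\Lambda=\cO[[u,y_0,\dots,y_s]]$. Lift their structure maps to $\Lambda_\infty\to\Lambda$, sending the variables to series without constant term. The product $\rho\otimes\theta$ in the cell $w$, together with $T_{v_0}\mapsto0$, defines a map $\mathbb T\otimes\Lambda\to\Lambda/\varpi$. Let $\p$ be its kernel, and put
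\[
H^j(Y)=H^j(Y,\Lambda)_\p,\qquad\bar H^j(Y)=H^j(Y,\Lambda/\varpi)_\p .
\]
Let $\low Y$ be the least $j$ with $\bar H^j(Y)\ne0$. If $H^*(Y,\Lambda)$ is $\Lambda$-torsion, the groups $H^j(Y)$ have finite length over $\Lambda_{(\varpi)}$. In that case
\begin{equation}\label{low}
H^j(Y)=0\quad\text{for }j\le\low Y,\qquad H^{\low Y+1}(Y)\neq0\quad\text{if }\low Y<\infty .
\end{equation}

\subsection{The main argument}
The proof uses the following two results.

\begin{thm}\label{A}
There are auxiliary places and deformations $\rho,\theta$ over $\Lambda/\varpi$ with the following properties.
\begin{enumerate}
\item There are primes $p_\nu\notin\Sigma_\nu$, split completely in $F$, with $\Delta=(\Delta_{p_\nu})\notin\p$.
\item The variable $y_0$ enters only through a twist of $\rho$ by a character $\psi_0:\Gamma_\Q\to(1+y_0)^{\Z_\ell}$ that is unramified at $\ell$, with $\psi_0(\Frob_\ell)\ne1$.
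\item $H^d(\partial X)=0$ for every word $w$ with $t(w)\le t_{\max}$.
\end{enumerate}
\end{thm}

\begin{proof}
The deformations are constructed in Section~\ref{galois}. Part (3) is proved in Section~\ref{cusp}.
\end{proof}

\begin{thm}\label{B}
For these deformations there is $j_1\in\Z\cup\{\infty\}$, with $j_1\ge\min(j_0,N-1)$, such that the following hold for every word $w$ with $H^d(\partial X)=0$.
\begin{enumerate}
\item If $w$ has type I and $t(w)=j_0+2$, then $j_1\le j_0$.
\item If $t(w)\le j_0$, then $j_1\neq t(w)-1$.
\item If $w$ has type II and $t(w)=j_0+1$, then $j_1\ne j_0$.
\end{enumerate}
\end{thm}

\begin{proof}
This is proved in Section~\ref{boundary}. The number $j_1$ is the least degree of the ordinary cohomology of $\GL_N$ at the eigensystem $\rho\oplus\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $j_0+2\le t_{\max}$, Theorem~\ref{A} applies to all words in Lemma~\ref{counts}. Parts (1) and (3) of Theorem~\ref{B} give $j_1<j_0$. Then $N\le j_1+1\le j_0$, so there is a word of count $j_1+1$. This contradicts part (2).

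So no non-Eisenstein class occurs below degree $q_0$. The dual of a non-Eisenstein ideal is non-Eisenstein, and the boundary of $X_K$ has no non-Eisenstein cohomology \cite{NT}. Poincar\'e duality now gives the vanishing above degree $q_0+l_0$.
\end{proof}

\section{Deformations and Selmer groups}\label{galois}

In this section we first deform $\bar\rho$ and $\bar\theta$ to representations with large monodromy, and then twist them twice. Let $\K=k((u))$. We replace it by a finite extension when necessary. For $\Gamma$-modules over $\K$ we use global duality and the Greenberg--Wiles formula. They follow from the usual statements, applied to a lattice modulo $u^j$ for almost all $\nu$, by letting $j\to\infty$; cf.\ \cite{Swe}.

\subsection{Large monodromy}

\begin{prop}\label{big}
There are deformations $\rho,\theta$ over $k[[u]]$ with the following properties over $\K$.
\begin{enumerate}
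\item For each of them, the identity component of the Zariski closure of the image contains an element with distinct eigenvalues.
\item For $v\mid\ell$, the constituents of $\theta|_{G_{F_v}}$ are the constant characters occurring in $\bar\theta|_{G_{F_v}}$.
\item For $\sigma\in\{\rho,\rho'\}$, the $\Gamma_F$-modules $\Hom(\sigma,\theta)$, $\Hom(\sigma,\theta')$, $\Hom(\theta,\theta')$ and the $\Gamma$-module $\Ind\Hom(\sigma,\theta')$ are absolutely irreducible.
\end{enumerate}
\end{prop}

\begin{proof}
We treat $\rho$; the construction of $\theta$ is the same, with disjoint primes. Consider the pairs $(h,\alpha)$, where $h$ is a semisimple element of $\bar\rho_0(G_{F(\mu_\ell)})$ and $\alpha$ is an eigenvalue of $h$. For each pair choose $M$ auxiliary places whose Frobenius acts by a scalar multiple of $h$. At each of them keep the variable $x_v$ belonging to $\alpha$ and set the others to zero.

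The patched minimal complex over $k[[x_v]]$ starts in degree $i$, and its ranks do not depend on $M$. So the locus $Z$ where its first differential vanishes is cut out by a number of equations independent of $M$. Over $Z$ the module $H^i$ is free of positive rank, and its Hecke algebra is finite and surjective over $Z$. By (G1) the reduced Hecke algebra carries a determinant. Requiring this to be constant on each $G_{F_v}$, $v\mid\ell$, imposes a bounded number of further equations, because local pseudodeformation rings are noetherian \cite{Che}.

Take an irreducible component of the resulting locus. By dimension, a bounded number of the $x_v$ vanish on it. If $M$ is large, it therefore has a $k[[u]]$-point at which, for each pair $(h,\alpha)$, some $x_v$ is non-zero. This defines $\rho$, and gives (2).

The decomposition group at such a place $v$ is commutative in $\Gamma_F$. Let $e_v$ be the integral spectral projector of $\rho(\Frob_v)$ belonging to $\alpha$. By (G1), a generator of inertia has semisimple part $(1+x_v)^{\pm1}e_v+(1-e_v)$, which has infinite order. So the Zariski closure of the image contains the cocharacter $\mu_v(x)=xe_v+1-e_v$. Let $H$ be the group generated by the conjugates of all these cocharacters. It is connected and normal. Hence it acts semisimply and is reductive.

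The reductions of the $e_v$ span the algebra of the normal subgroup $\bar H$ of $\bar\rho_0(G_F)$ generated by the $h$. The quotient by $\bar H$ is an extension of a cyclic group by an $\ell$-group. The irreducible projective representations of its subgroups in characteristic $\ell$ are one-dimensional. By Clifford theory $\bar H$ acts without multiplicities, so its commutant is a product of fields. The integral commutant of $H$ embeds into it modulo $u$. Hence $H$ also acts without multiplicities. For $\theta$, it acts absolutely irreducibly by Lemma~\ref{theta}(2).

Every root $\beta$ of $H$ pairs non-trivially with some conjugate $\mu$ of some $\mu_v$ in a fixed maximal torus. For a weight $\xi$ of $\rho$ we have
\[
\langle\xi,\beta^\vee\rangle\langle\beta,\mu\rangle=\langle\xi-s_\beta\xi,\mu\rangle\in\{0,\pm1\}.
\]
So all weights are minuscule. The weights of each constituent form one Weyl orbit with multiplicity one, and distinct constituents give distinct orbits. This proves (1).

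Finally, consider the normal subgroup of $\Gamma_F$ generated by inertia at the places used for $\theta$. It acts absolutely irreducibly on $\theta$, and trivially on $\theta',\rho,\rho'$ by (G1). This and the conjugate statement give (3).
\end{proof}

We can now arrange parts (1) and (2) of Theorem~\ref{A}. For (2), choose $\gamma\in\gamma_0\Gamma_{F_1}$ that fixes $\mu_{\ell^\infty}$ and moves some $\ell$-power root of $\ell$. Take primes with Frobenius $\gamma$, add the places above them to the auxiliary places, and let $\psi_0$ be the limit of Dirichlet characters of maximal $\ell$-power order modulo these primes. In the rest of this section we put $y_0=0$.

For (1), apply Proposition~\ref{big}(1) to the Zariski closure of the joint image of all $\Gamma_\Q$-conjugates of $\rho$ and $\theta$. We get $\gamma\in\gamma_0\Gamma_{F_1}$ that has distinct eigenvalues in each of them. Take $p_\nu$ with Frobenius $\gamma$, so that $p_\nu\equiv1\pmod\ell$. Within one of the four summands, ratios of eigenvalues are $1$-units different from $1$. Between two summands, they reduce to elements of order $\ell'>2N$. So $\Delta\notin\p$. Later twists by characters with values in $1$-units do not affect this.

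\subsection{Local conditions}
An \emph{ordering} of a word $w$ assigns, for each $v\mid\ell$, the characters of $\bar\theta|_{G_{F_v}}$ to the letters $\theta$, and by duality those of $\bar\theta'|_{G_{F_v}}$ to the letters $\theta'$. Different blocks then have disjoint residual constituents. There are finitely many ordered words.

Let $\mathfrak a\subset\cO[[G_{F_{v_0}}]]$ be the annihilator of the Tate modules of all $\ell$-divisible $\cO$-modules over $\cO_{F_{v_0}}$ that are connected with connected dual. For each $2$-block coming from a mark, fix a character whose twist moves the Hodge--Tate weights prescribed by $V_L$ to those of a Tate module, and makes the prescribed inertial type trivial.

A Galois module \emph{has shape $w$} if for each $v\mid\ell$ it has an increasing $G_{F_v}$-stable filtration indexed by the blocks, with the following properties. Each graded piece has only residual constituents assigned to its block, and the twisted pieces of the marked $2$-blocks are killed by $\mathfrak a$. This says that the module is killed by a certain ideal of $\cO[[G_{F_v}]]$, built from idempotents for the residual constituents. So the condition passes to subquotients and to extensions of scalars.

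\begin{lem}\label{flat}
Let $\alpha,\beta:G_{F_{v_0}}\to k^\times$ be characters whose ratio has order divisible by $\ell'$. The extensions of $\alpha$ by $\beta$ that are killed by $\mathfrak a$ form a proper subspace of $H^1(F_{v_0},\beta/\alpha)$.
\end{lem}

\begin{proof}
They form a subspace, compatibly with extension of $k$. Let $e,f$ be the ramification and residue degrees of $F_{v_0}$, so that $H^1$ has dimension $ef$. An extension killed by $\mathfrak a$ is a subquotient of a Tate module as above. So it has a finite flat model that is connected with connected dual. Its Kisin module \cite{Kis} is an extension of rank one modules, with Frobenius matrices
\[
\begin{pmatrix}a_jx^{r_j}&*\\0&b_jx^{s_j}\end{pmatrix},\qquad j\in\Z/f,\quad0\le r_j,s_j\le e,\quad\textstyle\sum s_j<ef .
\]
Such extensions are classified by the cokernel of the map
\[
(z_j)\mapsto(a_jx^{r_j}\varphi(z_{j-1})-b_jx^{s_j}z_j)
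\]
on $k[[x]]^f$. This map is injective since the two characters differ. For large $M$ it maps $x^Mk[[x]]^f$ onto $\prod x^{M+s_j}k[[x]]$. So its cokernel has dimension $\sum s_j<ef$.

The Kisin module determines the restriction of the class to the Kummer tower. This restriction is injective on $H^1$, because the Galois closure of the tower has degree prime to $\ell'$. Our subspace is thus covered by proper subspaces whose number is independent of $k$. Enlarging $k$ proves the lemma.
\end{proof}

Let $W$ be a $\Gamma$-module over $\K$ whose constituents have exponents in $\{\pm2,\pm4,\pm6\}$. It has no local cohomology at the finite places of $\Sigma_\nu$ away from $\ell$, and at $\ell$ it has only $H^1$. Given subspaces $L_v\subset H^1(F_v^+,W)$ for $v\mid\ell$, let $\Sel(W)$ be the Selmer group, with no condition at infinity. Let $\Sel^\perp(W)\subset H^1(\Gamma,W^*(1))$ be the dual Selmer group. Neither changes when auxiliary places are added. We have
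\begin{align*}
\chi(W)&:=\dim\Sel(W)-\dim\Sel^\perp(W)\\
&\phantom{:}=\sum_{v\mid\ell}\dim L_v+\sum_{v\mid\infty}\big(\dim Z^1(F^+_v,W)-\dim W\big).
\end{align*}

A representation of $\Gamma_F$ with a symmetric pairing as in \eqref{pairing} extends to a homomorphism from $\Gamma$ to the group $\mathcal G_{2N}$ of \cite[\S2.1]{CHT}. In particular, extensions of $\theta$ by $\theta'$ with such a pairing are classified by $H^1(\Gamma,\As)$, for an extension $\As$ of $\Hom(\theta,\theta')$ to $\Gamma$. At a real place, $Z^1(F_v^+,\As)$ is the space of symmetric matrices, also when $\ell=2$.

Fix an ordered word for which $\theta$ has shape $w$; no other ordering will occur. For a module $W$ of homomorphisms between filtered modules, let $W^+$ consist of those that preserve the filtrations, and take $L_v=H^1(F_v^+,W^+)$. For $W=\As$, each marked $2$-block gives a quotient $H^1(F_{v_0},\beta/\alpha)$ of this space. There we require in addition that the image lie in a fixed hyperplane containing the subspace of Lemma~\ref{flat}. Extensions of shape $w$ satisfy these conditions. Counting letters gives the following.
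\begin{itemize}
\item For $\Ind\Hom(\sigma,\sigma')$ we have $L_v=0$, so each constituent has $\chi\le0$.
\item $\chi(\Ind\Hom(\sigma,\theta'))\le2rnD-rnm<0$.
\item If $w$ has type II and $t(w)\le t_{\max}$, then $\chi(\As)\le t(w)-rn^2-2rnD-q(m)\le0$.
\end{itemize}

\subsection{A reciprocity law}
Let $\Gamma_1\subset\Gamma_{F_1}$ be the subgroup acting trivially on $\rho,\theta,\rho',\theta'$, on $\mu_{\ell^\infty}$, and on the $\ell$-power roots of the $\Sigma_\nu$-units of $F$. It is normal in $\Gamma$, and $\gamma_0$ is central in $\Gamma/\Gamma_1$. Put $\Omega=\gamma_0\Gamma_1$.

Let $v_j$ be a new auxiliary place with Frobenius $\gamma_j\in\Omega$. By class field theory there is a character $\psi_j:\Gamma_F\to(1+y_j)^{\Z_\ell}$ that is totally ramified at $v_j$, unramified elsewhere, and trivial at all places above the previous $\Sigma_\nu$. Let $\fz=\Ind_{\Gamma_F}^\Gamma\K$, and let $\dot\psi_j\in H^1(\Gamma,\fz)$ be the derivative of $\psi_j$ at $y_j=0$.

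Consider an extension of $\Gamma$-modules $0\to W\to\fb\to\fz\to0$, with local conditions on $W$, and assume:
\begin{enumerate}
\item[(a)] the exponents of $W$ all lie in $\{2,4,6\}$ or all lie in $\{-2,-4,-6\}$;
\item[(b)] $\Gamma_1$ acts unipotently on $\fb$, and its image has a filtration whose graded pieces are $\gamma_0$-equivariant subquotients of the additive group $W$;
\item[(c)] for $v\mid\ell$, the image of $H^0(F^+_v,\fz)$ in $H^1(F_v^+,W)$ lies in $L_v$.
\end{enumerate}
For $\gamma\in\Omega$ we have $\fb^\gamma\cong\fz$. Let $\fb_0$ be the span of all $\fb^\gamma$. It is a $\Gamma$-submodule. Put $W_0=\fb_0\cap W$.

\begin{lem}\label{recip}
There is a linear map $\xi\mapsto f_\xi$ from $\Sel^\perp(W)$ to functions on $\Omega$ with the following properties.
\begin{enumerate}
\item Let $v_1,\dots,v_s$ be new places as above. If $\sum a_j\dot\psi_j$ lifts to a class in $H^1(\Gamma,\fb)$ that comes from $L_v$ at each $v\mid\ell$, then $\sum a_jf_\xi(\gamma_j)=0$.
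\item If $f_\xi=0$, then $\xi$ maps to zero in $H^1(\Gamma,W_0^*(1))$.
\end{enumerate}
\end{lem}

\begin{proof}
The obstruction to lifting $\xi$ to $\tilde\xi\in H^1(\Gamma,\fb^*(1))$ is a class in $H^2(\cO_F[1/\Sigma_\nu],\K(1))$. Its local invariants vanish by (c), and $\cO_F[1/S]$ is principal. So a lift exists, and we choose it linearly in $\xi$. Let $h_\gamma\in\fb^\gamma$ lift $(1,0)\in\fz$, and put $f_\xi(\gamma)=\tilde\xi(\gamma)(h_\gamma)$.

For (1), sum the local pairings of $\tilde\xi$ with the given class. At infinity and above the previous $\Sigma_\nu$, the class comes from a local class of $W$ orthogonal to $\xi$. At $v_j$, the class $\tilde\xi$ is unramified and the given class sends a suitably normalized generator of inertia to $a_jh_{\gamma_j}$. So the pairing is $a_jf_\xi(\gamma_j)$. Everywhere else both classes are unramified.

For (2), let $\Gamma_2$ be the kernel of $\Gamma_1$ on $\fb$. For $\tau\in\Gamma_2$ we have $f_\xi(\tau\gamma)-f_\xi(\gamma)=\tilde\xi(\tau)(h_\gamma)$. The $h_\gamma$ generate $\fb_0$ as a $\Gamma$-module, so $\tilde\xi(\Gamma_2)$ kills $\fb_0$. The image of $\xi$ therefore lies in $H^1(\Gamma/\Gamma_2,W_0^*(1))$.

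This group is zero. By inflation-restriction and (b), it suffices that no non-zero additive $\gamma_0$-equivariant map goes from a subquotient of $W$ to a subquotient of $W^*$. Such a map would give $\zeta^{e\ell^j}=\zeta^{-e'}$ with $e,e'\in\{2,4,6\}$. But $e\ell^j$ is a square modulo $\ell'$, and $-e'$ is not.
\end{proof}

\subsection{Twisting}

\begin{prop}\label{abelian}
After twisting $\rho$ and $\theta$ by $k[[u]]$-valued characters that are trivial modulo $u$ and trivial at $\ell$, the following hold for every ordered word.
\begin{enumerate}
\item Every extension of shape $w$ of $\sigma$ by $\sigma'$, of $\sigma$ by $\theta'$, or of $\theta$ by $\sigma'$ is split. (The first term is the quotient.)
\item $\Sel(\As)=0$ or $\Sel^\perp(\As)=0$. If $w$ has type II and $t(w)\le t_{\max}$, then $\Sel(\As)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W$ be $\As$, or $\Ind\Hom(\sigma,\theta')$, or a constituent of $\Ind\Hom(\sigma,\sigma')$. It is irreducible. Twisting $\theta$ in the first case, and $\rho$ in the others, gives an action of $\fz$ on $W$. Suppose that $0\neq x\in\Sel(W)$ and $0\ne\xi\in\Sel^\perp(W)$.

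The action of $\fz$ on $x$ defines an extension $\fb$ satisfying (a)--(c). The lifts of $x$ along a first-order twist are cocycles with values in $\fb$. The extension does not split over $\Gamma_F$, so $W_0=W$. By Lemma~\ref{recip}, there is a place $v_1$ such that $x$ does not lift modulo $y_1^2$ along the twist by $\psi_1$.

The cocycles satisfying the local conditions are the solutions of a linear system over $k[[u,y_1]]$ in finitely many unknowns, namely their values on generators of $\Gamma$. As $x$ does not lift, the generic dimension of the solution space is smaller than its dimension at $y_1=0$. Now put $y_1=u^a$ with $a$ large. This lowers $\dim\Sel(W)$, and it raises none of the finitely many other Selmer ranks under consideration.

After finitely many steps, $\Sel(W)$ or $\Sel^\perp(W)$ vanishes in every case. If $\chi(W)\le0$, then $\Sel(W)=0$. This gives (2) and the first two cases of (1). The third case is dual to the second.
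\end{proof}

Fix these $\rho$ and $\theta$. For an ordered word of type I, a \emph{chain} is a continuous representation $M$ of $\Gamma_F$ over a finite extension of $\K$ with the following properties.
\begin{itemize}
\item It has shape $w$, and is block upper triangular with diagonal $\rho',\theta',\theta,\rho$.
\item The three consecutive extensions are non-split.
\item It comes with a symmetric pairing as in \eqref{pairing}, for which the flag is self-dual and which is the standard pairing on the graded pieces.
\end{itemize}
Let $\fn$ be the space of strictly block upper triangular matrices.

\begin{prop}\label{tangent}
There are new auxiliary places $v_1,\dots,v_s$ with the following property. Let $M$ be a chain for a word with $t(w)\le t_{\max}$. Consider its first-order deformations as a chain, in which $\rho$ may move in the family $\rho\psi_1\cdots\psi_s$. They form a space of dimension at most $s+\dim\fn+1$.
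\end{prop}

\begin{proof}
As $\fn$ has no local cohomology at new places, chains are unramified there. So the set of chains does not depend on the $v_j$.

Let $\fb=\fz\oplus\fn\subset\mathrm{ad}\,M$, where $\fz$ consists of the scalars on the two outer blocks. Let $\fn_\rho\subset\fn$ be the sum of the first block row and the last block column, so that $\fn/\fn_\rho=\As$. Let $L_v(\fn)\subset H^1(F_v^+,\fn^+)$ be the preimage of $L_v(\As)$. Conditions (a) and (b) are clear. Condition (c) holds because $(\fz\oplus\fn_\rho)^+$ surjects onto $\fz$.

A deformation is a cocycle in $\fb$ lifting some $\sum a_j\dot\psi_j$. At $\ell$ its class vanishes in $\mathrm{ad}\,M/(\mathrm{ad}\,M)^+$. This module has no trivial constituent, so the class comes from $\fb^+$. Since the $\psi_j$ are trivial at $\ell$, it comes from $L_v(\fn)$.

We compute $\chi(\fn)$. At $\ell$, the block $\Hom(\rho,\theta)$ and its mirror image contribute $2rn(m-D)$. The blocks from unprimed to primed letters contribute $t(w)$. At a real place, cocycles are symmetric matrices with zero blocks on the antidiagonal and on one side of it. They form a space of dimension $2nm+\binom{n+1}2+\binom{m+1}2$, while $\dim\fn=4nm+n^2+m^2$. Therefore
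\begin{equation}\label{euler}
\chi(\fn)=t(w)-2rnD-q(n)-q(m)\le1 .
\end{equation}

Next we show that $W_0\supset\fn_\rho$. The $\gamma_0$-equivariant projector $h$ onto $\rho'$ lies in $\fb_0$. The elements $\gamma h\gamma^{-1}-h$, for $\gamma\in\Gamma_F$, lie in $W_0\cap\Hom(M/\rho',\rho')$. As the first extension is non-split, this module surjects onto the irreducible quotient $\Hom(\theta',\rho')$.

Now apply $\tau-1$ for $\tau\in\Gamma_1$. On leading terms this is composition with the value $z(\tau)\in\Hom(\theta,\theta')$ of the middle cocycle. That cocycle is non-zero on $\Gamma_1$, because $\gamma_0$ is central in $\Gamma/\Gamma_1$. So we reach a non-zero submodule of $\Hom(\theta,\rho')$, hence all of it. Repeat this with the last cocycle. Its values on $\Gamma_1$ have no common kernel in the irreducible module $\rho$, so we reach all of $\Hom(\rho,\rho')$. Thus $W_0$ contains the first row, and by applying $c$ also the last column.

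Suppose that $f_\xi=0$. By Lemma~\ref{recip}(2), $\xi$ comes from $H^1(\Gamma,\As^*(1))$. The local conditions for $\fn$ surject onto those for $\As$, also at infinity. So $\xi$ comes from $\Sel^\perp(\As)$. This is zero by Proposition~\ref{abelian}(2), since the middle extension is a non-zero element of $\Sel(\As)$. Hence $\xi\mapsto f_\xi$ is injective.

Each $f_\xi$ is a polynomial of bounded degree in the matrix coefficients of the extension of $\fb$ by $\K(1)$ defined by $\tilde\xi$. These extensions have bounded length and constituents in a fixed finite list. As $\Gamma$ is topologically finitely generated, their matrix coefficients span a finite-dimensional space over $\overline\K$. So there are $\gamma_1,\dots,\gamma_s\in\Omega$ such that $\xi\mapsto(f_\xi(\gamma_j))_j$ is injective for all chains at once. Take $v_j$ with Frobenius $\gamma_j$.

By Lemma~\ref{recip}(1), the possible $(a_j)$ form a space of dimension at most $s-\dim\Sel^\perp(\fn)$. The deformations with all $a_j=0$ form a space of dimension at most $\dim\fn+\dim\Sel(\fn)$. Now use \eqref{euler}.
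\end{proof}

The deformations of Theorem~\ref{A} are $\rho\psi_0\psi_1\cdots\psi_s$ and $\theta$. They occur in degrees $i$ and $i_\theta$, because twisting by a character of the determinant is an isomorphism on cohomology.

\section{Congruences with cusp forms}\label{cusp}

In this section we prove Theorem~\ref{A}(3). Fix a word $w$.

\subsection{Statements}

\begin{prop}\label{rational}
The boundary strata of $X_\nu$ have no cohomology with coefficients in $\Lambda_\nu[1/\ell]$. The spherical Hecke algebra acts semisimply on $H^*(X_\nu,\Lambda_\nu)\otimes\Qlb$. The Galois representation $\br$ of each eigensystem has a symmetric pairing, and has shape $w$ for some ordering. If a subrepresentation of $\br$ residually contains $\bar\sigma$, then it contains $\bar\sigma'$.
\end{prop}

Let $\mathbf T_\nu\subset\prod_\br\Qlb$ be the image of the spherical Hecke algebra, and put $\mathbf T=\prod^*\mathbf T_\nu$. Let $R=k[[u,y_1,\dots,y_s]]$.

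\begin{prop}\label{ribet}
If $t(w)\le t_{\max}$, the $R$-valued spherical eigensystem attached to $\rho\psi_1\cdots\psi_s$ and $\theta$ does not factor through $\mathbf T$.
\end{prop}

\subsection{Classes in characteristic zero}

\begin{proof}[Proof of Proposition~\ref{rational}]
By \cite{Fra}, an eigensystem in the rational cohomology of $X_\nu$ or of a stratum is induced from a cuspidal representation of a Levi subgroup. For a stratum the Levi subgroup is proper. No two constituents of $\bar\br$ differ by $\bar\epsilon$, so all $b_j$ in (G3) are $1$. Thus (G2) and (G3) give a de Rham representation $\br$ that satisfies semisimplified local-global compatibility at $\ell$.

Ordinarity implies that the Newton polygon of $\br|_{G_{F_v}}$ meets the Hodge polygon at the end of each block. The Hodge--Tate weights are distinct, so weak admissibility gives a filtration with one graded piece for each block; cf.\ \cite[\S3.1]{CN}. Each piece has the Hodge--Tate weights of its block. Its semisimplified Weil--Deligne representation is given by the corresponding factor of the Jacquet module. Its determinant is given by the eigencharacter of $Z_L$, up to a power of $\epsilon$.

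So the residual determinant of each piece has exponent equal to the sum of the exponents of its letters. This forces the two runs to reduce to $\bar\rho$ and $\bar\rho'$. It then forces every other block to reduce to characters of $\bar\theta$ and $\bar\theta'$ according to its letters.

After twisting, the piece of a marked $2$-block is semistable with the weights of a Tate module. Its Frobenius trace is not a unit, because $T_{v_0}\in\tilde\m$. So its slopes lie strictly between the extreme values. It is therefore crystalline, and comes from an $\ell$-divisible group that is connected with connected dual \cite{Kis}. Thus $\br$ has shape $w$. The unmarked Hodge--Tate weights of a summand of $\br$ are those of the letters that it residually contains.

If the Levi subgroup is proper, then $\br$ contains $\br_1\oplus\br_1'$ with $\br_1$ as in (G2). The summand $\br_1$ has two unmarked weights $h_1\neq h_2$, and $\br_1'$ has the weights $h_1+e$ and $h_2+e$ for some $e$. The equality $h_1+(h_2+e)=h_2+(h_1+e)$ contradicts \eqref{generic}. So the strata have no rational cohomology. The cohomology of $X_\nu$ is then interior. Hence it is semisimple and comes from the discrete spectrum, and (G3) gives the pairing.

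Finally, any summand $\br_1$ of such an $\br$ is pure of weight $2N-1$. So the Hodge--Tate weights of $\br_1$ and of $\br_1'$ have the same sum. By \eqref{generic}, if $\br_1$ residually contains $\bar\sigma$, then so does $\br_1'$.
\end{proof}

\subsection{Ribet's method}

\begin{proof}[Proof of Proposition~\ref{ribet}]
Suppose that we have $\mathbf T\to R$. As $R$ is a domain and there are finitely many orderings, we may keep only the $\br$ with one fixed ordering.

Let $\mathbf E_\nu$ be the image of $\mathbf T_\nu[G_F]$ in $\prod_\br M_{2N}(\Qlb)$. It is a generalized matrix algebra with four blocks \cite{BC09}, \cite[Theorem 2.22]{Che}. The radical of $\mathbf E_\nu\otimes_{\mathbf T_\nu}k$ has fourth power zero, and the Galois group acting has boundedly many generators. So $\mathbf E_\nu$ has boundedly many generators as a $\mathbf T_\nu$-module. Hence $\mathbf E=\prod^*\mathbf E_\nu$ is finite over $\mathbf T$. There is a continuous map $\Gamma_F\to(\mathbf E\otimes_{\mathbf T}R)^\times$, and all $\mathbf E\otimes_{\mathbf T}R$-modules have shape $w$. Let $e,e'\in\mathbf E$ be rank one idempotents belonging to $\bar\sigma,\bar\sigma'$.

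Choose a minimal prime of $\mathbf T$ inside the kernel of $\mathbf T\to R$. It extends to $\prod^*\prod_\br\Qlb$. We obtain a field $\mathbb L$ and a representation of $\mathbf E$ on $\mathbb L^{2N}$ with a perfect symmetric pairing. By Proposition~\ref{rational}, $e'\mathbf E_\nu e$ is non-zero in every $\br$. As it has boundedly many generators, $e'\mathbf Ee$ is non-zero on $\mathbb L^{2N}$.

Let $\mathfrak P=(y_1,\dots,y_s)\subset R$. After extending $\mathbb L$, we can compose two valuations to find a valuation ring $\mathbb W$ of $\mathbb L$ containing the image of $\mathbf T$, a prime $\mathfrak w\subset\mathbb W$, and a local injection $R_{\mathfrak P}\to\mathbb W/\mathfrak w$ of $\mathbf T$-algebras.

Let $M$ be the $\mathbf E\otimes\mathbb W$-module generated by a non-zero vector in the image of $e$. It is finite free over $\mathbb W$. Its reduction $\bar M$ modulo the maximal ideal has constituents among $\rho,\theta,\theta',\rho'$, each at most once. It has cosocle $\sigma$, and it contains $\sigma'$. By Proposition~\ref{abelian}(1), only $\theta$ can lie directly below $\sigma$, and only $\theta'$ directly below $\theta$. So $\bar M$ is uniserial, with constituents $\sigma,\theta,\theta',\sigma'$ from top to bottom.

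Scale the pairing so that it is integral on $M$ and non-zero on $\bar M$. It gives a non-zero map $\bar M\to\bar M'$ between uniserial modules with the same sequence of distinct constituents. Such a map is an isomorphism, so the pairing is perfect. The middle extension now shows that $\Sel(\As)\ne0$. By Proposition~\ref{abelian}(2), $w$ has type I.

Let $\mathcal X$ be the $R_{\mathfrak P}$-scheme of representations of $\mathbf E\otimes_{\mathbf T}R$ with a pairing that satisfy the conditions defining a chain, with $\rho\psi_1\cdots\psi_s$ in place of $\rho$. It is of finite type. Over the fraction field of $\mathbb W/\mathfrak w$, the module $M/\mathfrak w$ has four constituents. A composition series induces a flag in $M/\mathfrak w$ that lifts the unique one of $\bar M$. So in a suitable basis, $M/\mathfrak w$ is a $\mathbb W/\mathfrak w$-point of $\mathcal X$. Thus $\mathcal X$ has an irreducible component $\mathcal Z$ that dominates $R_{\mathfrak P}$ and meets the special fibre.

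Consider the block upper triangular matrices with scalar diagonal blocks $(a,b,b^{-1},a^{-1})$. They form a connected group of dimension $\dim\fn+2$, which acts on $\mathcal Z$ by change of basis. The stabilizers are finite, because a uniserial module with distinct constituents has only scalar automorphisms. So the generic fibre of $\mathcal Z$ has dimension at least $\dim\fn+2$.

By the dimension formula, $\mathcal Z$ has dimension at least $s+\dim\fn+2$ at a closed point of its special fibre. After a finite extension of $k[[u]]$ this point is rational. It is then a chain, and by Proposition~\ref{tangent} its tangent space has dimension at most $s+\dim\fn+1$. This is a contradiction.
\end{proof}

\subsection{Vanishing in the middle degree}\label{torsion}
Let $C_\nu$ be the minimal complex of a boundary stratum, or of $\partial X_\nu$. The complex $C_\nu\otimes_{\Lambda_\nu}\cO$ is independent of $\nu$, and by Proposition~\ref{rational} some $\varpi^e$ is null-homotopic on it. Lift a homotopy to $C_\nu$, and let $f_\nu\in\Lambda_\nu$ be the determinant of the resulting null-homotopic endomorphism. By Cayley--Hamilton, $f_\nu$ is null-homotopic. The image $f\in\Lambda$ of $(f_\nu)$ has non-zero constant term. In particular, the cohomology of the strata is $\Lambda$-torsion, and \eqref{low} applies to it.

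\begin{proof}[Proof of Theorem~\ref{A}(3)]
By Proposition~\ref{ribet} there is $x=(x_\nu)\notin\p$ such that $x_\nu$ kills $H^d(X_\nu,\Lambda_\nu)[1/\ell]$. By Theorem~\ref{uniform}, $\Delta^{c_0}$ kills $H^{d-1}(X_\nu,\Lambda_\nu/\varpi^e)$ for all $e$, and hence the torsion in $H^d(X_\nu,\Lambda_\nu)$. So $\Delta^{c_0}x$ kills $H^d(X_\nu,\Lambda_\nu)$, and $f_\nu\Delta^{c_0}x$ kills $H^d_c(X_\nu,\Lambda_\nu)$.

The higher groups $H^j_c(X_\nu,\Lambda_\nu)$ are killed by $\Delta^{c_0}$. By the Tor spectral sequence, $f_\nu\Delta^{c_0(d+1)}x$ kills $H^d_c(X_\nu,V)$ for every $V$. Hence $H^d_c(X)$ is torsion over $\Lambda_{(\varpi)}$, and so is $H^d(X)$. But $\bar H^{d-1}(X)=0$, so $H^d(X)$ is torsion-free, and therefore zero. As $H^{d+1}_c(X)=0$, the excision sequence gives $H^d(\partial X)=0$.
\end{proof}

\section{Boundary cohomology}\label{boundary}

In this section we prove Theorem~\ref{B}.

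\subsection{Faces and corners}
By (G1), a stratum contributes only if the general linear factors of its Levi subgroup carry sums of constituents of $\bar\br$. This leaves three \emph{faces}, with Levi subgroups $\GL_N$, $\GL_n\times G_m$ and $\GL_m\times G_n$, and two \emph{corners}, with Levi subgroups $\GL_n\times\GL_m$ and $\GL_m\times\GL_n$. The Mayer--Vietoris spectral sequence of the closed faces has two columns. So if $H^d(\partial X)=0$, then
\begin{equation}\label{MV}
H^{d-1}(\text{faces})\twoheadrightarrow H^{d-1}(\text{corners}),\qquad H^d(\text{faces})\hookrightarrow H^d(\text{corners}).
\end{equation}
Each stratum decomposes according to the residual eigensystems of its Levi subgroup. We need the following summands.
\[
\begin{array}{c|c|c}
\text{summand}&\text{Levi subgroup}&\text{eigensystem on the general linear factors}\\\hline
\cE&\GL_N&\bar\rho\oplus\bar\theta\\
\cK&\GL_n\times G_m&\bar\rho\\
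\cA&\GL_n\times\GL_m&(\bar\rho,\bar\theta)\\
\cA'&\GL_n\times\GL_m&(\bar\rho,\bar\theta')\\
\cB&\GL_m\times\GL_n&(\bar\theta,\bar\rho)
\end{array}
\]
The face $\cE$ restricts only to $\cA\oplus\cB$, and $\cK$ only to $\cA\oplus\cA'$. No other summand restricts to $\cA$. Let $\cK_c$ be the fibre of $\cK\to\cA\oplus\cA'$. It is obtained by taking compact supports on $G_m$.

The variable $y_0$ lets us discard most cells. Consider a cell in Lemma~\ref{geom} for a Levi subgroup with a factor $\GL_n$ carrying $\rho$, and work over the fraction field of $\Lambda/\varpi$. Since $y_0$ enters only through a twist of that factor, a uniformizer in the centre of the block $\rho$ at $v\mid\ell$ has eigenvalues of the form $\beta\,\psi_0(\Frob_v)^e$. Here $\beta$ is algebraic over $\mathrm{Frac}\,R$. The integer $e$ is the number of coordinates of $\GL_n$ that the cell places in this block, minus the number of mirror coordinates that it places there. Now $\psi_0(\Frob_v)$ is transcendental over $\mathrm{Frac}\,R$, and $e=n$ at $\p$. Therefore:
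\begin{equation}\label{cell}
\text{only a cell in which $\GL_n$ fills the blocks $\rho$ contributes at $\p$.}
\end{equation}

\subsection{The face $\cK$}

\begin{lem}\label{klingen}
If $w$ has type I, then $H^{d-1}(\cK)=0$. If $w$ has type II, then $H^d(\cK)\to H^d(\cA\oplus\cA')$ is surjective.
\end{lem}

\begin{proof}
By \eqref{cell} only the cell $w$ contributes. So $\bar H^*(\cK)$ is a localization of the tensor product of cohomology of $\GL_n$ and ordinary cohomology of $G_m$, shifted by $l_w$. The operator $\Delta$ for $G_m$ divides the Satake image of the one for $G$, so it is invertible here. By Theorem~\ref{uniform}, the second factor lies in degrees $\ge rm^2$, and with compact supports in degrees $\le rm^2$. The first factor lies in degrees $[0,rn^2-1]$.

In type I, the run $\rho$ precedes $\rho'$ and at least $m$ letters $\theta,\theta'$. So $l_w\ge rn^2+2rnm$ and $\low\cK\ge d$. In type II, it follows $\rho'$ and precedes at most $m$ such letters. So $l_w\le2rnm$, and $\bar H^j(\cK_c)=0$ for $j\ge d$. All the integral groups have finite length, so $H^{d-1}(\cK)=0$ in the first case and $H^{d+1}(\cK_c)=0$ in the second.
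\end{proof}

\subsection{The face $\cE$}
Let $E$ denote the patched mod $\varpi$ cohomology of $\GL_N$ that is ordinary for the parabolic with blocks \eqref{unprimed}. We use the fixed principal level on the block $\GL_n$. We take the tame character, and localize at the eigensystem, that $\rho\otimes\theta$ on $\GL_n\times\GL_m$ gives in the cell \eqref{unprimed}. This eigensystem includes the action of the whole centre of the Levi subgroup at $\ell$. Let $A$ and $B$ be the corresponding objects for the boundary strata of $\GL_N$ with Levi subgroups $\GL_n\times\GL_m$ and $\GL_m\times\GL_n$. None of these depends on $w$. Put
\[
j_1=\low E .
\]

\begin{lem}\label{gl}
We have $\low A=j_0$, $\low B>j_0$ and $j_1\ge\min(j_0,N-1)$.
\end{lem}

\begin{proof}
By \eqref{cell}, one cell contributes to each of $A$ and $B$. For $A$, the shift counts the letters $\theta$ after $\rho$, and equals $2rnD$. The deformations occur in degrees $i$ and $i_\theta$, and their minimal complexes start in these degrees. The K\"unneth formula gives $\low A=j_0$.

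For $B$ the shift is $2rn(m-D)$. The eigensystems on $\GL_m$ and $\GL_n$ are those for $A$ twisted by $\bar\epsilon^{\,n}$ and $\bar\epsilon^{-m}$. Away from $\ell$ this follows from the Satake transform, and at $\ell$ from comparing the two characters $\delta_w$. So $\low B\ge i+i_\theta+2rn(m-D)>j_0$.

If $j_1<j_0$, the classes in $\bar H^{j_1}(E)$ vanish on the boundary. They then come from compactly supported cohomology, so $j_1\ge N-1$.
\end{proof}

The map $\cE\to\cA\oplus\cB$ is induced, along the Siegel parabolic, from restriction to the boundary of $\GL_N$. Take the graded pieces of Lemma~\ref{geom} for the Siegel cell $w$. Localize them further at the eigensystem used for $E$, including its tame character; this eigensystem lies over $\p$. Call the results $\cE_w$, $\cA_w$ and $\cB_w$.

By Lemma~\ref{geom}(2), the kernels and cokernels of the maps between their cohomology groups are subquotients of those for $\cE,\cA,\cB$. Their cohomology groups are also subquotients of those of $\cE,\cA,\cB$, so \eqref{low} applies to them.

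\begin{lem}\label{siegel}
We have $\low\cE_w=j_1+d-t(w)$, $\low\cA_w=j_0+d-t(w)$ and $\low\cB_w>j_0+d-t(w)$.
\end{lem}

\begin{proof}
The shift $l_w$ counts the pairs with an unprimed letter before a primed one. If there are no $2$-blocks, it equals $d-t(w)$. Modulo $\varpi$ the three objects are then shifts of sums of copies of $E,A,B$, and we conclude by Lemma~\ref{gl}.

Otherwise $l_w=d-t(w)-\#\{\text{marks}\}$, and we must show that each mark raises the least degree by one. At a mark we take the $\GL_2(\cO_{F_{v_0}})$-cohomology of a representation induced from a Borel subgroup. Let $U_0\cong\cO_{F_{v_0}}$ be the group of integral points of its unipotent radical. By Shapiro's lemma and Hochschild--Serre, the result is filtered by the cohomology of the compact torus with coefficients twisted by $H^j(U_0,k)[-j]$, for $0\le j\le[F_{v_0}:\Q_\ell]$.

Up to commuting invertible operators, $T_{v_0}$ acts on the $j$-th term as the sum of pullback and transfer along multiplication by a uniformizer of $F_{v_0}$. Both products of these two maps are zero. Pullback is invertible for $j=0$ and nilpotent otherwise. Transfer is invertible in the top degree and nilpotent otherwise. As $T_{v_0}\in\p$, exactly the terms with $0<j<[F_{v_0}:\Q_\ell]$ survive.

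After our localization, each of these terms is a successive extension of copies of $E[-j]$, and likewise for $A$ and $B$. There is one copy for each occurrence in $H^j(U_0,k)$ of the character $(x,y)\mapsto\tau_0(y/x)$ used to define $\kappa_w$. This character occurs in $H^1(U_0,k)=\Hom(\cO_{F_{v_0}},k)$. So the least degree rises by exactly one.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{B}]
The lower bound on $j_1$ is in Lemma~\ref{gl}. We use Lemma~\ref{siegel} and \eqref{low} throughout.

(1) By \eqref{MV} and Lemma~\ref{klingen}, the map $H^{d-1}(\cE)\to H^{d-1}(\cA)$ is surjective. Hence so is $H^{d-1}(\cE_w)\to H^{d-1}(\cA_w)$. The target is non-zero, since $\low\cA_w=d-2$. So $\low\cE_w\le d-2$, that is, $j_1\le j_0$.

(2) Suppose that $j_1=t(w)-1$. Then $\low\cE_w=d-1$, so $H^d(\cE_w)\neq0$. As $t(w)\le j_0$, we have $H^d(\cA_w)=H^d(\cB_w)=0$. So $H^d(\cE)\to H^d(\cA\oplus\cB)$ is not injective. This contradicts \eqref{MV}.

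(3) Suppose that $j_1=j_0$. Again $H^d(\cE_w)\neq0$ and $H^d(\cB_w)=0$. So there is a non-zero $x\in H^d(\cE)$ that restricts to zero on $\cB$. By Lemma~\ref{klingen}, some $x'\in H^d(\cK)$ has the same restriction to $\cA$ as $x$, and restricts to zero on $\cA'$. The pair $(x,x')$ lies in the kernel of the second map in \eqref{MV}. This is a contradiction.
\end{proof}

\end{document}
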